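\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\begin{document}

\title[H\"older continuity with a time-measurable $N$-function]{H\"older continuity for parabolic equations in Musielak--Orlicz spaces without time regularity or doubling of the $N$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

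\begin{abstract}
We study scalar parabolic equations in divergence form whose flux is controlled by an $N$-function $M(t,x,s)$ that is merely measurable in time. We prove that bounded weak solutions are continuous, and H\"older continuous in space. The function $M$ satisfies a balance condition in space and has lower growth index larger than one. It need not be doubling, and it may switch between singular and degenerate behaviour in an arbitrary way. If $M$ has a polynomial upper bound, solutions are H\"older continuous in time as well. For the Dirichlet problem the estimates hold up to the lateral boundary, and they extend to equations with additive noise. The result covers the $p(t,x)$-Laplacian and double phase equations with no continuity assumption in time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the continuity of weak solutions to
\begin{equation}\label{eq:main}
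\partial_t u-\DIV_x A(t,x,u,\nabla_x u)=0\qquad\text{in }Q_T:=(0,T)\times D,
\end{equation}
where $D\subset\R^d$ is a bounded open set and $d\ge1$. The flux is only measurable in $(t,x)$. It is tied to an $N$-function $M(t,x,s)$ and its convex conjugate $M^*$ by an inequality of the type
$$
M(t,x,|\xi|)+M^*(t,x,|A(t,x,u,\xi)|)\le c\,A(t,x,u,\xi)\cdot\xi+g(t,x).
$$

For $M=s^p$, bounded solutions are H\"older continuous. This is due to De Giorgi and Nash for $p=2$, to DiBenedetto \cite{DB86} in the degenerate case $p>2$, and to Chen and DiBenedetto \cite{CD} in the singular case $p<2$. See \cite{DB,DGV,Liao} for other proofs and \cite{LZ} for a recent treatment of forcing terms.

Hwang and Lieberman \cite{HL} extended the theorem to doubling Orlicz functions $M(s)$ that are either degenerate or singular. Exponents $p(t,x)$ that are log-H\"older continuous in both variables were treated in \cite{XC,AZ}. For double phase equations we refer to \cite{BS} and to Kim, Moring and S\"arki\"o \cite{KMS}, who consider $M=s^p+a(t,x)s^q$ with $2\le p<q\le p+\kappa$ and $a\in C^{\kappa/2,\kappa}$. Generalized Orlicz growth was studied in \cite{SV}. These results require $M$ to be doubling and impose a continuity-type condition on its dependence on time.

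Existence theory has recently dispensed with such conditions. Bul\'i\v{c}ek, Gwiazda and Skrzeczkowski \cite{BGS} solved the Dirichlet problem for $N$-functions that are merely measurable in $t$. Gwiazda, Wo\'znicki, Wr\'oblewska-Kami\'nska and Zimmermann \cite{GWWZ} did the same for stochastic equations; see also \cite{BGSW} for fluids. The idea of these papers is to regularize in space only and to truncate the regularized solution. This yields an energy equality under a purely spatial condition on $M$.

It is then natural to ask whether such solutions are continuous. To our knowledge this has been open even for
$$
\partial_t u=\DIV_x\big(a(t,x)|\nabla_x u|^{p(t)-2}\nabla_x u\big),
$$
where $a$ and $p$ are measurable, $a$ is bounded between positive constants, and $p$ takes only the values $3/2$ and $3$. The classical proofs meet three obstacles.
\begin{enumerate}[label=(P\arabic*)]
\item Averages in time do not act on the energy space, so the usual derivation of Caccioppoli inequalities is unavailable.
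\item Intrinsic cylinders are built by freezing $M$ at one instant. They also depend on whether small amplitudes diffuse faster or slower than large ones. Here this may change on every time interval.
\item Without doubling, multiplicative cut-off functions produce terms that cannot be estimated.
\end{enumerate}

We answer the question affirmatively, assuming no regularity in time, no doubling condition, and no distinction between the singular and the degenerate case.

For (P1) we use the regularization of \cite{BGS,GWWZ}. For (P3) we compare the solution with a cone instead of multiplying it by a cut-off function. For (P2) we give each amplitude its own time variable, obtained by integrating $M$ in $t$. The main new step is Lemma \ref{lem:step}. During a fixed amount of this time, the $L^2$ deficit of a nonnegative solution below a cone decreases by a fixed amount, provided that the height of the cone is halved. The only comparison between the time variables of different amplitudes that we need follows from convexity.

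Several ingredients have known ancestors. Shrinking a sublevel set in finitely many steps by a differential inequality goes back to \cite{CD}. The scheme of expansion of positivity is that of \cite{DGV,Liao}. Truncation along barriers, and compactness proofs of De Giorgi's intermediate value lemma, appear in \cite{CV,CCV}. In the stochastic application we follow \cite{GWWZ} in subtracting the stochastic integral and arguing path by path.

Section \ref{sec:spaces} fixes the function spaces, and Section \ref{sec:main} contains the assumptions and results. Section \ref{sec:expansion} proves the expansion of positivity, from which the theorems are deduced in Section \ref{sec:proofs}. The energy equality is proved in Appendix \ref{app:energy}. Three classical facts are collected in Appendix \ref{app:aux}.

\section{Musielak--Orlicz spaces}\label{sec:spaces}

Only elementary properties of these spaces are needed.

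\begin{Def}[$N$-function]
A Young function is a convex function $m:[0,\infty)\to[0,\infty)$ that vanishes only at $0$ and satisfies $m(s)/s\to\infty$ as $s\to\infty$. An (isotropic) $N$-function is a Borel function $M:Q_T\times[0,\infty)\to[0,\infty)$ such that every $M(t,x,\cdot)$ is a Young function and $M(t,x,s)\le m(s)$ for a fixed Young function $m$. Its convex conjugate is
$$
M^*(t,x,\eta):=\sup_{s\ge0}\big(s\eta-M(t,x,s)\big).
$$
\end{Def}

By definition and by convexity,
\begin{equation}\label{eq:young}
s\eta\le M(t,x,s)+M^*(t,x,\eta),\qquad M(t,x,\lambda s)\ge\lambda M(t,x,s)\quad\text{for }\lambda\ge1.
\end{equation}
The second inequality holds for $M^*$ as well.

\begin{Def}[The space $L_M(Q_T)$]
A measurable function $f$ belongs to $L_M(Q_T)$ if $M(t,x,|f|/\lambda)\in L^1(Q_T)$ for some $\lambda>0$. The space $L_{M^*}(Q_T)$ is defined in the same way.
\end{Def}

Both are vector spaces, and $L_M(Q_T)$ contains the bounded functions. By \eqref{eq:young}, the product of a function in $L_M(Q_T)$ and a function in $L_{M^*}(Q_T)$ is integrable.

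\section{Notation, assumptions, and the main results}\label{sec:main}

We write $B_r(x)$ for open balls, $B:=B_1(0)$, $z_+:=\max(z,0)$ and $\nabla:=\nabla_x$. Oscillations of measurable functions are essential ones. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the numbers $d,p,\sigma,\Lambda$ introduced below.

\subsection{Assumptions on $M$, $A$ and $D$}

\begin{Ass}[The $N$-function]\label{ass:M}
There are $p>1$ and $\Lambda\ge1$ such that, for all $t\in(0,T)$ and $x,y\in D$,
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $M(t,x,\lambda s)\ge\Lambda^{-1}\lambda^pM(t,x,s)$ for $\lambda,s\ge1$,
\item\label{M2} $M(t,x,1)\ge\Lambda^{-1}$,
\item\label{M3} $M(t,x,s)\le M(t,y,\Lambda s)$ for $1\le s\le|x-y|^{-1}$.
\end{enumerate}
\end{Ass}

No condition relates two different times, and the upper bound $m$ is arbitrary. Condition \ref{M3} is a form of the spatial balance condition of \cite{BGS,GWWZ}. Some condition in $x$ is necessary even for stationary solutions \cite{FMM}. We do not try to relax it in the way that was recently done for elliptic equations in \cite{ABD}. By \ref{M1} and \ref{M2},
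\begin{equation}\label{eq:lower}
M(t,x,s)\ge\Lambda^{-2}s^p\qquad\text{for }s\ge1.
\end{equation}

\begin{Ass}[The flux]\label{ass:A}
The map $A:Q_T\times\R\times\R^d\to\R^d$ is a Carath\'eodory function. There are $\sigma\in(1+d/p,\infty)$ and $0\le g\in L^\sigma(Q_T)$ such that
\begin{equation}\label{eq:structure}
M\Big(t,x,\frac{|\xi|}{\Lambda}\Big)+M^*\Big(t,x,\frac{|A(t,x,z,\xi)|}{\Lambda}\Big)\le\Lambda\,A(t,x,z,\xi)\cdot\xi+g(t,x)
\end{equation}
for a.e. $(t,x)$ and all $z,\xi$.
\end{Ass}

Monotonicity of $A$ is not assumed. The next assumption is used only for boundary estimates. It holds for Lipschitz domains.

\begin{Ass}[The domain]\label{ass:D}
There is $\theta\in(0,1]$ such that $|B_r(x)\setminus D|\ge\theta|B_r(x)|$ for all $x\in\partial D$ and $r\in(0,1]$.
\end{Ass}

\subsection{Main results}

\begin{Def}\label{def:sol}
A weak solution of \eqref{eq:main} is a function
$$
u\in L^\infty(0,T;L^2(D))\cap L^1(0,T;W^{1,1}(D))
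$$
such that $\nabla u\in L_M(Q_T)$, $\bA:=A(\cdot,\cdot,u,\nabla u)\in L_{M^*}(Q_T)$ and $\partial_tu=\DIV\bA$ in $\mathcal D'(Q_T)$. It solves the Dirichlet problem if in addition $u\in L^1(0,T;W^{1,1}_0(D))$. In that case we extend $u$ and $g$ by zero outside $D$.
\end{Def}

Since $\bA\in L^1(Q_T)$, a weak solution has a representative that is weakly continuous from $[0,T]$ to $L^2(D)$. We always work with this representative.

\begin{thm}\label{thm:interior}
Let Assumptions \ref{ass:M} and \ref{ass:A} hold. There is $\alpha=\alpha(d,p,\sigma,\Lambda)\in(0,1)$ with the following property. Every bounded weak solution of \eqref{eq:main} is continuous on $(0,T]\times D$. If $\mathcal K\subset(0,T]\times D$ is compact, $(t,x),(s,y)\in\mathcal K$ and $r\in(0,1]$, then
\begin{equation}\label{eq:holder}
|u(t,x)-u(s,y)|\le Cr^\alpha\qquad\text{whenever}\quad|x-y|\le r,\quad|t-s|\le\frac{r^2}{m(1/r)}.
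\end{equation}
The constant $C$ depends only on $d,p,\sigma,\Lambda$, $\|u\|_\infty$, $\|g\|_{L^\sigma}$ and the distance from $\mathcal K$ to the parabolic boundary of $Q_T$.
\end{thm}

In particular, if $m(s)\le Cs^q$ for $s\ge1$, then $u$ is locally H\"older continuous in time with exponent $\alpha/(q+2)$. Locally bounded solutions are covered by passing to subcylinders. For the Dirichlet problem, boundedness need not be assumed.

\begin{thm}\label{thm:dirichlet}
Let Assumptions \ref{ass:M}, \ref{ass:A} and \ref{ass:D} hold, and let $u$ solve the Dirichlet problem with $u(0)\in L^\infty(D)$. Then $u$ is bounded, is continuous on $(0,T]\times\overline D$, and vanishes on $(0,T]\times\partial D$. Estimate \eqref{eq:holder} holds on $\mathcal K=[\tau,T]\times\overline D$ for every $\tau>0$, with $\alpha=\alpha(d,p,\sigma,\Lambda,\theta)$.
\end{thm}

\begin{cor}\label{cor:stoch}
Let $D$ be a Lipschitz domain, and let Assumptions \ref{ass:M} and \ref{ass:A} hold with $A=A(t,x,\xi)$. Let $W$ be a cylindrical Wiener process on $L^2(D)$. Let $h$ be a predictable, square integrable process with values in the Hilbert--Schmidt operators from $L^2(D)$ to $W^{k,2}_0(D)$, where $k>1+d/2$. Suppose that
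$$
\diff u-\DIV A(t,x,\nabla u)\diff t=h\diff W
$$
in the sense of distributions. Suppose also that, almost surely, $u(0)\in L^\infty(D)$ and $u$ has the integrability and the zero boundary values of Definition \ref{def:sol}.

Then there is a deterministic $\alpha>0$ such that, almost surely, $u$ is continuous on $(0,T]\times\overline D$ and $\sup_{t\in[\tau,T]}\|u(t)\|_{C^\alpha(\overline D)}<\infty$ for every $\tau>0$.
\end{cor}

The solutions constructed in \cite{GWWZ} for additive noise have the required integrability and boundary values.

\begin{rem}[Examples]
Assumption \ref{ass:M} holds in each of the following cases. In all of them the dependence on $t$ is only measurable.
\begin{enumerate}[label=(\roman*)]
\item $M=s^{p(t,x)}$, where $1<p^-\le p(t,x)\le p^+<\infty$ and $p$ is log-H\"older continuous in $x$, uniformly in $t$. Indeed, $s^{p(t,x)-p(t,y)}$ is bounded for $1\le s\le|x-y|^{-1}$.
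\item $M=s^p+a(t,x)s^q$, where $0\le a\in L^\infty(0,T;C^{\kappa}(\overline D))$ and $1<p\le q\le p+\kappa$. Indeed, $|a(t,x)-a(t,y)|s^q\le Cs^p$ in the same range of $s$. The case $p<2<q$ is allowed.
\item Any $N$-function $M(t,s)$ satisfying \ref{M1} and \ref{M2}. For instance, $M$ may equal $s^{3/2}$ on an arbitrary Borel set of times and $e^{s^2}-1$ on its complement.
\end{enumerate}
\end{rem}

\begin{rem}[The modulus in time]
Without an upper bound on the growth of $m$, H\"older continuity in time can fail. Let $D=B$, $T=2$ and $u_0=1-|x|^b$. Take $b<1$ so close to $1$ that $|\nabla u_0|^2\in L^\sigma(B)$ for some $\sigma>1+d/2$.

For $t\le1$ put $M=s^2$, $A=\xi-\nabla u_0$ and $u=u_0$. For $t>1$ put $M=e^{s^2}-1$ and $A=\nabla_\xi M(|\xi|)$, and continue $u$ by the solution of the Dirichlet problem \cite{BGS}. The assumptions of Theorem \ref{thm:dirichlet} hold with $p=\Lambda=2$ and $g=2|\nabla u_0|^2$.

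Suppose that $u$ is $\gamma$-H\"older continuous in time near $(1,0)$. For every finite $k$ we have $\nabla u\in L^k((1,2)\times B)$. Hence, for small $|x|$, there is $t\in(1,1+|x|^{1/\gamma})$ with $\|\nabla u(t)\|_{L^k}\le C_k|x|^{-1/(\gamma k)}$. Morrey's inequality gives
$$
|x|^b=|u_0(x)-u_0(0)|\le C|x|+C_k|x|^{1-(d+1/\gamma)/k}.
$$
This is false for large $k$ and small $|x|$.
\end{rem}

\section{Expansion of positivity}\label{sec:expansion}

Throughout this section $u$ is a weak solution, and we fix $x_0\in D$, $r\in(0,1]$, $L\in\R$ and a compact interval $I\subset[0,T]$ of positive length. We let $w$ be one of the functions $L-u$ and $L+u$, and we assume that
$$
w\ge0\qquad\text{a.e. in }I\times B_{2r}(x_0).
$$
By weak continuity, $w(t)\ge0$ a.e. in $B_{2r}(x_0)$ for every $t\in I$. We call $a\in[r,\Lambda^{-3}]$ an \emph{admissible level} if one of the following holds:
\begin{itemize}
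\item $B_{2r}(x_0)\subset D$;
\item Assumption \ref{ass:D} holds, $u$ solves the Dirichlet problem, and $L\ge a$.
\end{itemize}

\subsection{The time variable of a level and the energy inequality}

For an admissible level $a$ we define
\begin{equation}\label{eq:clock}
\beta_a(t):=\frac{M(t,x_0,\Lambda^3a/r)}{a^2},\qquad K_a(t_1,t_2):=\int_{t_1}^{t_2}\beta_a(t)\diff t.
\end{equation}
The function $\beta_a$ is bounded above and below by positive numbers, so $K_a$ defines a bi-Lipschitz change of time. By \eqref{eq:young},
\begin{equation}\label{eq:compare}
\beta_{a/2}\le2\beta_a.
\end{equation}

Let $\zeta(y):=1-|y|$. For $y\in B$ and $h\in[0,1)$ we put
$$
v(t,y):=\frac{w(t,x_0+ry)}{a},\qquad z_h:=(\zeta-h-v)_+,\qquad g_a(t,y):=\frac{g(t,x_0+ry)}{a^2\beta_a(t)}.
$$
Then $0\le z_h\le1$, and $z_h$ vanishes on $\partial B$. The size of $g$ is measured by
$$
e_a:=\Big(\int_I\int_Bg_a^\sigma\,\beta_a\diff y\diff t\Big)^{1/\sigma}.
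$$
By \eqref{eq:lower} we have $e_a^\sigma\le C\|g\|_{L^\sigma}^\sigma a^{-2}r^{-d}(r/a)^{p(\sigma-1)}$. Equivalently,
\begin{equation}\label{eq:error}
e_a^\sigma\le C\|g\|_{L^\sigma}^\sigma\Big(\frac{r^{\alpha_1}}{a}\Big)^{2+p(\sigma-1)},\qquad\alpha_1:=\frac{p(\sigma-1)-d}{p(\sigma-1)+2}\in(0,1).
\end{equation}

\begin{lem}\label{lem:energy}
Let $a$ be admissible and $h\in[0,1)$. Then $t\mapsto\int_Bz_h^2\diff y$ is absolutely continuous on $I$, and for a.e. $t\in I$,
\begin{equation}\label{eq:energy}
\frac{\diff}{\diff t}\int_Bz_h^2\diff y+c\,\beta_a\int_B|\nabla_yz_h|^p\diff y\le C\beta_a\int_{\{z_h>0\}}(1+g_a)\diff y.
\end{equation}
\end{lem}

\begin{proof}
Replacing $u$ by $-u$ and $A$ by $-A(t,x,-z,-\xi)$ if necessary, we may assume that $w=L-u$. Let
$$
\ell(x):=L-a\Big(\zeta\Big(\frac{x-x_0}{r}\Big)-h\Big),\qquad x\in\R^d.
$$
Then $|\nabla\ell|=a/r$ and $\ell\ge L-a$. The function $(u-\ell)_+$ equals $az_h$ in $B_r(x_0)$, after the change of variables, and it vanishes in $B_{2r}(x_0)\setminus B_r(x_0)$.

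Apply Proposition \ref{prop:energy} with a function $\psi$ that is supported in $B_{2r}(x_0)$ and equals $1$ on $B_r(x_0)$. Let $E_t:=\{x\in B_r(x_0):u(t,x)>\ell(x)\}$, which is contained in $D$. We obtain
$$
\frac12\frac{\diff}{\diff t}\int_{B_r(x_0)}(u-\ell)_+^2\diff x\le\int_{E_t}\Big(-\bA\cdot\nabla u+\frac ar|\bA|\Big)\diff x.
$$
By \eqref{eq:young}, $\Lambda\frac ar|\bA|\le M^*(t,x,|\bA|/\Lambda)+M(t,x,\Lambda^2a/r)$. Together with \eqref{eq:structure}, this bounds the right-hand side by
\begin{equation}\label{eq:rhs}
\frac1\Lambda\int_{E_t}\Big(M\Big(t,x,\frac{\Lambda^2a}{r}\Big)-M\Big(t,x,\frac{|\nabla u|}{\Lambda}\Big)+g\Big)\diff x.
\end{equation}

Since $1\le a/r$ and $\Lambda^3a/r\le1/r$, condition \ref{M3} gives, for $x\in E_t$,
$$
M(t,x,\Lambda^2a/r)\le a^2\beta_a(t)\le M(t,x,\Lambda^4a/r).
$$
We have $|\nabla u|=(a/r)|\nabla_yv|$. The upper bound for $a^2\beta_a$ and \ref{M1} yield
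$$
M(t,x,|\nabla u|/\Lambda)\ge\Lambda^{-1}a^2\beta_a(t)\big(\Lambda^{-5p}|\nabla_yv|^p-1\big).
$$
Indeed, \ref{M1} applies where $|\nabla_yv|\ge\Lambda^5$, and elsewhere the right-hand side is negative. Insert these bounds into \eqref{eq:rhs} and divide by $a^2r^d$. As $|\nabla_yz_h|\le(1+|\nabla_yv|)\mathbf 1_{\{z_h>0\}}$, inequality \eqref{eq:energy} follows.
\end{proof}

For a nonnegative function $f$ on $B$, its \emph{deficit} below the cone $\zeta$ is
$$
\mathcal J(f):=\frac{\int_B(\zeta-f)_+^2\diff y}{\int_B\zeta^2\diff y}\in[0,1].
$$
We set $J_a(t):=\mathcal J(v(t))$, so that $J_{a/2}(t)=\mathcal J(2v(t))\le J_a(t)$.

Integrate \eqref{eq:energy} with $h=0$ and use H\"older's inequality. We find $c_1>0$ and $C_1\ge1$ such that
\begin{equation}\label{eq:J}
J_a(t_2)+c_1\int_{t_1}^{t_2}\beta_a\int_B|\nabla_yz_0|^p\diff y\diff t\le J_a(t_1)+C_1\big(K_a(t_1,t_2)+e_a\big)
\end{equation}
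whenever $t_1\le t_2$ belong to $I$ and $K_a(t_1,t_2)\le1$.

\subsection{Decrease of the deficit}

The next lemma expresses the fact that Sobolev functions do not jump.

\begin{lem}\label{lem:nojump}
For every $\nu\in(0,1/4)$ and $R>0$ there is $\mu=\mu(d,p,\nu,R)\in(0,\nu]$ with the following property. If $0\le f\in W^{1,1}(B)$ satisfies
$$
\nu\le\mathcal J(f)\le1-\nu\qquad\text{and}\qquad\mathcal J(f)-\mathcal J(2f)\le\mu,
$$
then $\int_B|\nabla(\zeta-f)_+|^p\diff y\ge R$.
\end{lem}

\begin{proof}
Otherwise there are functions $f_n\ge0$ with $\nu\le\mathcal J(f_n)\le1-\nu$ and $\mathcal J(f_n)-\mathcal J(2f_n)\to0$, such that $Z_n:=(\zeta-f_n)_+$ is bounded in $W^{1,p}(B)$. Since $p>1$, a subsequence converges a.e. to some $Z\in W^{1,p}(B)$ with $0\le Z\le\zeta$.

We have $(\zeta-2f_n)_+=(2Z_n-\zeta)_+$, so dominated convergence gives
$$
\int_B\big(Z^2-(2Z-\zeta)_+^2\big)\diff y=0.
$$
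The integrand is positive where $0<Z<\zeta$ and zero elsewhere. Thus $Z/\zeta\in W^{1,p}_{\mathrm{loc}}(B)$ takes only the values $0$ and $1$, and so it is constant. Then $\mathcal J(f_n)$ tends to $0$ or to $1$, a contradiction.
\end{proof}

\begin{lem}\label{lem:step}
For every $\nu\in(0,1/4)$ there are $\delta,\eta\in(0,1)$, depending only on $d,p,\sigma,\Lambda,\nu$, with the following property. Let $a$ and $a/2$ be admissible, with $e_a,e_{a/2}\le\eta$. Let $t_1<t_2$ be points of $I$ with $K_a(t_1,t_2)=\delta$. Then, for every $\Gamma\in[2\nu,1-2\nu]$,
$$
J_a(t_1)\le\Gamma\quad\Longrightarrow\quad J_{a/2}(t_2)\le\Gamma-\delta.
$$
\end{lem}

\begin{proof}
Let $R:=(C_1+2)/c_1$ and take $\mu$ from Lemma \ref{lem:nojump}. Put
$$
\delta:=\frac{\mu}{12C_1},\qquad\eta:=\frac{\delta}{C_1}.
$$
By \eqref{eq:J},
\begin{equation}\label{eq:persist}
J_a(t)\le\Gamma+C_1\delta+\delta\le\Gamma+\mu/2\qquad\text{for all }t\in[t_1,t_2].
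\end{equation}

Suppose first that $J_{a/2}(t)\le\Gamma-\mu/2$ for some $t\in[t_1,t_2]$. By \eqref{eq:compare} we have $K_{a/2}(t,t_2)\le2\delta\le1$. Hence \eqref{eq:J}, applied at the level $a/2$, gives
$$
J_{a/2}(t_2)\le\Gamma-\mu/2+2C_1\delta+\delta\le\Gamma-\mu/4\le\Gamma-\delta.
$$

In the remaining case, \eqref{eq:persist} shows that
$$
\nu\le\Gamma-\mu/2<J_{a/2}(t)\le J_a(t)\le\Gamma+\mu/2\le1-\nu\qquad\text{for all }t\in[t_1,t_2].
$$
By Lemma \ref{lem:nojump}, $\int_B|\nabla_yz_0|^p\diff y\ge R$ for a.e. such $t$. Now \eqref{eq:J} at the level $a$ gives
$$
J_{a/2}(t_2)\le J_a(t_2)\le\Gamma-c_1R\delta+C_1\delta+\delta=\Gamma-\delta.\qedhere
$$
\end{proof}

\subsection{From a small deficit to a pointwise bound}

The assumption $\sigma>1+d/p$ is equivalent to
\begin{equation}\label{eq:chi}
\chi:=\Big(1-\frac1\sigma\Big)\Big(1+\frac pd\Big)-1>0.
\end{equation}

\begin{lem}\label{lem:DG}
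There are $\nu_0,\delta_0,\eta_0\in(0,1)$, depending only on $d,p,\sigma,\Lambda$, with the following property. Let $a$ be admissible with $e_a\le\eta_0$. Let $t_1<t_2$ be points of $I$ with $K_a(t_1,t_2)=\delta_0$ and $J_a(t_1)\le\nu_0$. Then
$$
w\ge a/4\qquad\text{a.e. in }(t',t_2)\times B_{r/4}(x_0),
$$
where $t'$ is defined by $K_a(t',t_2)=\delta_0/2$.
\end{lem}

\begin{proof}
We use $\tau=K_a(t_1,t)\in[0,\delta_0]$ as the time variable. Then \eqref{eq:energy} holds with $\beta_a$ replaced by $1$, and $\|g_a\|_{L^\sigma((0,\delta_0)\times B)}\le\eta_0$.

\emph{Step 1.} Let $h_j:=\frac12-2^{-j-2}$ and $\tau_j:=\frac{\delta_0}2(1-2^{-j})$, and put
$$
X_j:=\big|\{(\tau,y)\in(\tau_j,\delta_0)\times B:z_{h_j}>0\}\big|.
$$
Multiply \eqref{eq:energy} by the continuous function of $\tau$ that vanishes up to $\tau_j$, equals $1$ after $\tau_{j+1}$, and is affine in between. Since $z_{h_j}\le1$ and $X_j\le|B|$, we obtain
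\begin{align*}
\sup_{\tau_{j+1}\le\tau\le\delta_0}\int_Bz_{h_j}^2\diff y+\int_{\tau_{j+1}}^{\delta_0}\int_B|\nabla_yz_{h_j}|^p\diff y\diff\tau
&\le C2^j\delta_0^{-1}X_j+CX_j^{1-1/\sigma}\\
&\le C2^j\delta_0^{-1}X_j^{1-1/\sigma}.
\end{align*}
Where $z_{h_{j+1}}>0$ we have $z_{h_j}>2^{-j-3}$. Lemma \ref{lem:embedding} therefore gives
$$
X_{j+1}\le Cb^j\delta_0^{-(1+p/d)}X_j^{1+\chi}
$$
for some $b=b(d,p)>1$. By Lemma \ref{lem:iteration} there is $c_2>0$, independent of $\delta_0$, such that $X_j\to0$ provided that
\begin{equation}\label{eq:threshold}
X_0\le c_2\delta_0^n,\qquad n:=\big\lceil(1+p/d)/\chi\big\rceil.
\end{equation}
In that case $z_{1/2}=0$ for $\tau>\delta_0/2$. Hence $v\ge\zeta-\frac12\ge\frac14$ for such $\tau$ and $|y|\le\frac14$, which is the claim.

\emph{Step 2.} It remains to verify \eqref{eq:threshold}. For $i=0,\dots,n$ let
$$
S_i:=\sup_{0\le\tau\le\delta_0}\big|\{y\in B:z_{i/(4n)}(\tau,y)>0\}\big|.
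$$
Integrate \eqref{eq:energy} from $\tau=0$, and use $z_h\le z_0$ at that time. This gives
$$
S_{i+1}\le16n^2\sup_\tau\int_Bz_{i/(4n)}^2\diff y\le C_2(\nu_0+\eta_0+\delta_0S_i)
$$
with $C_2=C_2(d,p,\sigma,\Lambda)\ge1$. If $\delta_0\le1/(2C_2)$, it follows that
$$
X_0\le\delta_0S_n\le|B|\,C_2^n\,\delta_0^{n+1}+2C_2(\nu_0+\eta_0).
$$
We first choose $\delta_0$ so small that the first term is at most $c_2\delta_0^n/2$. We then choose $\nu_0$ and $\eta_0$ so small that the second term obeys the same bound.
\end{proof}

Combining the last two lemmas gives the main result of this section.

\begin{prop}[Expansion of positivity]\label{prop:expansion}
For every $\Gamma\in(0,1)$ there are $N\in\N$ and $\delta,\eta\in(0,1)$, depending only on $d,p,\sigma,\Lambda,\Gamma$, with the following property. Suppose that the levels $2^{-i}a$, $0\le i\le N$, are admissible and satisfy $e_{2^{-i}a}\le\eta$. Let $t_0<\dots<t_{N+1}$ be points of $I$ with
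\begin{equation}\label{eq:times}
K_{2^{-i}a}(t_i,t_{i+1})=\delta\quad\text{for }0\le i<N,\qquad K_{2^{-N}a}(t_N,t_{N+1})=\delta_0.
\end{equation}
If $J_a(t_0)\le\Gamma$, then
$$
w\ge2^{-N-2}a\qquad\text{a.e. in }(t',t_{N+1})\times B_{r/4}(x_0),
$$
where $K_{2^{-N}a}(t',t_{N+1})=\delta_0/2$.
\end{prop}

\begin{proof}
Let $\nu:=\frac12\min(\nu_0,1-\Gamma,\frac14)$. Take $\delta$ and $\eta$ from Lemma \ref{lem:step}, and decrease $\eta$ so that $\eta\le\eta_0$. Put $N:=\lceil1/\delta\rceil$ and $\Gamma_i:=\max(1-2\nu-i\delta,2\nu)$.

By Lemma \ref{lem:step} and induction, $J_{2^{-i}a}(t_i)\le\Gamma_i$ for $0\le i\le N$. Since $\Gamma_N=2\nu\le\nu_0$, Lemma \ref{lem:DG} applies at the level $2^{-N}a$.
\end{proof}

The times in \eqref{eq:times} depend on $M$ but not on $u$. We can therefore choose them backwards from a prescribed final time.

\section{Proofs of the main results}\label{sec:proofs}

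\subsection{Boundedness for the Dirichlet problem}

Let $u$ be as in Theorem \ref{thm:dirichlet}, and let $k\ge k_0:=\|u(0)\|_\infty$. Apply Proposition \ref{prop:energy} with $\ell=k$ and with $\psi=1$ on $D$. By \eqref{eq:structure} and \eqref{eq:lower},
\begin{align*}
\sup_t\int_D(u-k)_+^2\diff x+\int_{Q_T}|\nabla(u-k)_+|^p\diff x\diff t
&\le C\int_{\{u>k\}}(1+g)\diff x\diff t\\
&\le C\|1+g\|_{L^\sigma(Q_T)}|\{u>k\}|^{1-1/\sigma}.
\end{align*}
For $R>0$ let $k_j:=k_0+R(1-2^{-j})$ and $X_j:=|\{u>k_j\}|\le|Q_T|$. Lemma \ref{lem:embedding} and \eqref{eq:chi} give
$$
X_{j+1}\le C\|1+g\|_{L^\sigma(Q_T)}^{1+p/d}\big(2^{j+1}/R\big)^{p(d+2)/d}X_j^{1+\chi}.
$$
By Lemma \ref{lem:iteration}, $X_j\to0$ if $R$ is large enough. Thus $u\le k_0+R$. The same argument applies to $-u$, so $u$ is bounded.

\subsection{Decay of the oscillation}

We prove Theorems \ref{thm:interior} and \ref{thm:dirichlet} together. For Theorem \ref{thm:interior} we set $\theta:=1$.

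\emph{Step 1: constants.} Take $N,\delta,\eta$ from Proposition \ref{prop:expansion} with $\Gamma:=1-4^{-d-2}\theta\ge\frac12$, and put
$$
\rho:=\frac{2^{-3N-4}\delta_0}{N+1},\qquad\lambda:=\min\big(2^{-N-4}\Lambda^{-3},\,1-\rho^{\alpha_1}\big).
$$
Fix $\bar t\in(0,T]$ and $x_0\in D$. For a radius $r_0\in(0,\frac14]$ to be chosen, define
\begin{gather*}
r_n:=\rho^nr_0,\qquad\omega_0:=\max(1,2\|u\|_\infty),\\
\omega_{n+1}:=\omega_n-\lambda\min(\omega_n,1),\qquad a_n:=\frac{\min(\omega_n,1)}{4\Lambda^3}.
\end{gather*}
Then $(1-\lambda)a_n\le a_{n+1}\le a_n$.

At stage $n$ we shall use a radius $r\in\{r_n,4r_n\}$ and the levels $a=2^{-i}a_n$, $0\le i\le N$. Since $1-\lambda\ge\rho^{\alpha_1}$, all these pairs satisfy
$$
r^{\alpha_1}/a\le2^{N+4}\Lambda^3r_0^{\alpha_1}.
$$
In view of \eqref{eq:error}, we can choose $r_0$ so small that $r\le a$ and $e_a\le\eta$ for all of them. We also require
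\begin{equation}\label{eq:start}
(N+1)\Lambda^2(2^{N+4}r_0)^p\le\bar t.
\end{equation}
For Theorem \ref{thm:interior} we require in addition that $B_{8r_0}(x_0)\subset D$. The radius $r_0$ can be chosen uniformly for $(\bar t,x_0)$ in $\mathcal K$.

\emph{Step 2: time intervals.} Let
$$
s_n:=2^{-N-2}\Lambda^3\frac{a_n}{r_n}\in\Big[1,\frac1{r_n}\Big],\qquad b_n(t):=\frac{M(t,x_0,s_n)}{a_n^2}.
$$
Every function $\beta_a$ used at stage $n$ satisfies
$$
b_n\le\beta_a\le4^Na_n^{-2}M(\cdot,x_0,2^{N+2}s_n).
$$
We have $s_{n+1}\ge s_n/(2\rho)$ and $a_{n+1}\le a_n$. By \eqref{eq:young} and the choice of $\rho$, it follows that
\begin{equation}\label{eq:nested}
b_n\le\beta_a\qquad\text{and}\qquad b_{n+1}\ge\frac{2^{-3N-3}}{\rho}\,\beta_a=\frac{2(N+1)}{\delta_0}\,\beta_a.
\end{equation}

Let $I_n$ be the compact interval with right end point $\bar t$ such that
$$
\int_{I_n}b_n\diff t=N+1.
$$
The interval $I_0\subset[0,\bar t\,]$ exists by \eqref{eq:lower} and \eqref{eq:start}, because $s_0=2^{-N-4}/r_0$. By \eqref{eq:nested}, the remaining intervals exist and $I_{n+1}\subset I_n$. Since $a_n\ge r_n$ and $s_n\le1/r_n$,
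\begin{equation}\label{eq:length}
|I_n|\ge\frac{r_n^2}{m(1/r_n)}.
\end{equation}

\emph{Step 3: induction.} We claim that
\begin{equation}\label{eq:osc}
\osc_{I_n\times B_{8r_n}(x_0)}u\le\omega_n\qquad\text{for all }n\ge0.
\end{equation}
This is clear for $n=0$. Assume it for some $n$. Let $u^+$ and $u^-$ be the essential supremum and infimum of $u$ on $I_n\times B_{8r_n}(x_0)$.

If $u^+-u^-\le\omega_n/2$, the claim for $n+1$ is immediate. We may therefore assume that $u^+-u^->\omega_n/2\ge2a_n$.

Set $r:=r_n$ if $B_{2r_n}(x_0)\subset D$, and $r:=4r_n$ otherwise. Starting from $t_{N+1}:=\bar t$, define $t_N,\dots,t_0$ by \eqref{eq:times} with $a=a_n$. By the first inequality in \eqref{eq:nested}, the integral of $b_n$ over each interval $(t_i,t_{i+1})$ is at most $1$. Hence all these times exist and lie in $I_n$.

We now show that one of the nonnegative functions $w=u^+-u$ and $w=u-u^-$ has admissible levels and satisfies $J_{a_n}(t_0)\le\Gamma$.

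Suppose that $B_{2r_n}(x_0)\subset D$. The sum of the two functions exceeds $2a_n$, so at each point one of them is at least $a_n$. Their deficits at time $t_0$ therefore add up to at most $1$, and one of them is at most $\frac12\le\Gamma$.

Suppose that $B_{2r_n}(x_0)\not\subset D$, which can happen only for the Dirichlet problem. Choose $\bar x\in\partial D$ with $|\bar x-x_0|<2r_n$. We have $u^-\le0\le u^+$, so one of the numbers $u^+$ and $-u^-$ is at least $a_n$. Call it $L$ and take the corresponding $w$. Its levels are admissible, and $w=L\ge a_n$ outside $D$. On $B_{r_n}(\bar x)$ we have $\zeta((x-x_0)/r)\ge\frac14$. Assumption \ref{ass:D} thus gives $J_{a_n}(t_0)\le1-4^{-d-2}\theta=\Gamma$.

In both cases Proposition \ref{prop:expansion} yields $w\ge2^{-N-2}a_n$ a.e. in $(t',\bar t\,)\times B_{r_n/4}(x_0)$. Consequently,
$$
\osc_{(t',\bar t\,)\times B_{r_n/4}(x_0)}u\le\omega_n-2^{-N-2}a_n\le\omega_{n+1}.
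$$
The second inequality in \eqref{eq:nested} and the definition of $t'$ give $\int_{t'}^{\bar t}b_{n+1}\diff t\ge N+1$. Hence $I_{n+1}\subset[t',\bar t\,]$. Since also $8r_{n+1}\le r_n/4$, estimate \eqref{eq:osc} holds for $n+1$.

\emph{Step 4: conclusion.} As long as $\omega_n>1$, it decreases by $\lambda$ at each stage. Afterwards it is multiplied by $1-\lambda$. With $n_0:=\lceil\omega_0/\lambda\rceil$ we obtain
$$
\omega_n\le\omega_0(1-\lambda)^{n-n_0}=\omega_0(1-\lambda)^{-n_0}\Big(\frac{r_n}{r_0}\Big)^\alpha,\qquad\alpha:=\frac{\log(1-\lambda)}{\log\rho}\in(0,\alpha_1].
$$
The point $(\bar t,x_0)$ is arbitrary. By \eqref{eq:length} and \eqref{eq:osc}, $u$ therefore has a representative that is continuous on $(0,T]\times D$. For the Dirichlet problem, the extension by zero is continuous on $(0,T]\times\R^d$, and so $u$ vanishes on the lateral boundary.

The function $r\mapsto r^2/m(1/r)$ is increasing. For $r\in(r_{n+1},r_n]$, estimate \eqref{eq:holder} thus follows from \eqref{eq:osc}, applied with $(\bar t,x_0)$ equal to the later of the two points. For $r>r_0$ it follows from the boundedness of $u$. This proves Theorems \ref{thm:interior} and \ref{thm:dirichlet}.\qed

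\subsection{The stochastic equation}

\begin{proof}[Proof of Corollary \ref{cor:stoch}]
Let $Z(t):=\int_0^th\diff W$. Almost surely $Z\in C([0,T];W^{k,2}_0(D))$, so the extension of $Z$ by zero belongs to $C([0,T];C^1(\R^d))$. Fix such a path. Then $u-Z$ solves the Dirichlet problem for the flux
$$
\widetilde A(t,x,\xi):=A(t,x,\xi+\nabla Z(t,x)),
$$
and its initial value is bounded.

Omitting the variables $(t,x)$, convexity and \eqref{eq:young} give
\begin{gather*}
M\Big(\frac{|\xi|}{2\Lambda}\Big)\le M\Big(\frac{|\xi+\nabla Z|}{\Lambda}\Big)+m(|\nabla Z|),\\
\Lambda\widetilde A\cdot\nabla Z\le M^*\Big(\frac{|\widetilde A|}{2\Lambda}\Big)+m(2\Lambda^2|\nabla Z|),\qquad
2M^*\Big(\frac{|\widetilde A|}{2\Lambda}\Big)\le M^*\Big(\frac{|\widetilde A|}{\Lambda}\Big).
\end{gather*}
Together with \eqref{eq:structure}, these imply
$$
M\Big(\frac{|\xi|}{2\Lambda}\Big)+M^*\Big(\frac{|\widetilde A|}{2\Lambda}\Big)\le\Lambda\widetilde A\cdot\xi+g+2m(2\Lambda^2|\nabla Z|).
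$$
The left-hand side is nonnegative, so we may double the right-hand side. Thus $\widetilde A$ satisfies Assumption \ref{ass:A} with $2\Lambda$ in place of $\Lambda$ and with $2g+4m(2\Lambda^2|\nabla Z|)\in L^\sigma(Q_T)$ in place of $g$.

Theorem \ref{thm:dirichlet} now applies to $u-Z$, and its exponent does not depend on the path. Adding $Z$ completes the proof.
\end{proof}

\appendix

\section{The energy equality}\label{app:energy}

The argument of this appendix is that of \cite{BGS,GWWZ}. We give the details because we need non-constant levels and the identity at every time, under the balance condition \ref{M3}. The first lemma replaces Jensen's inequality.

\begin{lem}\label{lem:jensen}
Let $(t,x)\in Q_T$ and $\varepsilon>0$. Let $\pi$ be a Borel measure on $D\cap\overline{B_\varepsilon(x)}$ of mass at most $1$, and let $H\ge0$ be measurable. If $0\le s\le1/\varepsilon$ and $2\Lambda s\le\int H\diff\pi$, then
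$$
M(t,x,s)\le m(1)+\int M(t,y,H(y))\diff\pi(y).
$$
\end{lem}

\begin{proof}
We may assume that $s\ge1$. By \eqref{eq:young} and \ref{M3}, for $\pi$-a.e. $y$,
$$
H(y)\le\Lambda s\Big(1+\frac{M(t,y,H(y))}{M(t,y,\Lambda s)}\Big)\le\Lambda s\Big(1+\frac{M(t,y,H(y))}{M(t,x,s)}\Big).
$$
Integrate with respect to $\pi$ and use $2\Lambda s\le\int H\diff\pi$.
\end{proof}

\begin{prop}\label{prop:energy}
Let $u$ be a weak solution and $0\le t_1\le t_2\le T$. Let $\ell$ and $\psi$ be Lipschitz functions on $\R^d$, where $0\le\psi\le1$ and $\psi$ has compact support. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $\supp\psi\subset D$;
\item Assumption \ref{ass:D} holds, $u$ solves the Dirichlet problem, and $\ell\ge0$.
\end{enumerate}
If $(u-\ell)_+\nabla\psi=0$ a.e. in $(t_1,t_2)\times D$, then
$$
\frac12\Big[\int_D(u-\ell)_+^2\psi\diff x\Big]_{t_1}^{t_2}=-\int_{t_1}^{t_2}\int_D\bA\cdot\nabla(u-\ell)_+\,\psi\diff x\diff t.
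$$
\end{prop}

\begin{proof}
Let $f:=u-\ell$, $T_k(z):=\min(z_+,k)$ and $G_k(z):=\int_0^zT_k$. We show that, without the hypothesis on $(u-\ell)_+\nabla\psi$,
\begin{equation}\label{eq:truncated}
\Big[\int_DG_k(f)\psi\diff x\Big]_{t_1}^{t_2}=-\int_{t_1}^{t_2}\int_D\bA\cdot\nabla\big(T_k(f)\psi\big)\diff x\diff t.
\end{equation}
The proposition then follows by letting $k\to\infty$, since $\bA\cdot\nabla f\in L^1(Q_T)$ and $f(t)\in L^2(D)$ for every $t$. Fix $\lambda_1>0$ such that $M^*(t,x,|\bA|/\lambda_1)\in L^1(Q_T)$.

\emph{Case (a).} Let $\varrho_\kappa$ be an even standard mollifier in $x$, supported in $B_\kappa(0)$, with $\kappa$ small. We write $F^\kappa:=\varrho_\kappa*F$. On $\supp\psi$, the function $f^\kappa$ is absolutely continuous in time and $\partial_tf^\kappa=\DIV\bA^\kappa$. Hence
\begin{equation}\label{eq:mollified}
\Big[\int_DG_k(f^\kappa)\psi\diff x\Big]_{t_1}^{t_2}=-\int_{t_1}^{t_2}\int_D\bA\cdot\nabla\varphi_\kappa\diff x\diff t,\qquad\varphi_\kappa:=\big(T_k(f^\kappa)\psi\big)^\kappa.
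\end{equation}
The left-hand side converges to that of \eqref{eq:truncated}, because $f^\kappa(t)\to f(t)$ in $L^2(\supp\psi)$ for every $t$. Moreover, $\nabla\varphi_\kappa\to\nabla(T_k(f)\psi)$ in $L^1(Q_T)$. Here we use that $\nabla f=0$ a.e. on $\{f=0\}\cup\{f=k\}$.

Let $H:=(|\nabla u|+\|\nabla\ell\|_\infty+k\|\nabla\psi\|_\infty)\mathbf 1_D$, and choose $\lambda_0$ such that $F:=M(t,x,H/\lambda_0)\in L^1(Q_T)$. We extend $F$ by zero. We have the two pointwise bounds
$$
|\nabla\varphi_\kappa|\le Ck/\kappa,\qquad|\nabla\varphi_\kappa|\le\varrho_\kappa*\varrho_\kappa*H.
$$
Put $\lambda:=\max(2\Lambda\lambda_0,2Ck)$ and apply Lemma \ref{lem:jensen} with $\varepsilon=2\kappa$ and $H/\lambda_0$ in place of $H$. This gives
$$
M(t,x,|\nabla\varphi_\kappa|/\lambda)\le m(1)+\varrho_\kappa*\varrho_\kappa*F.
$$
Therefore, by \eqref{eq:young},
$$
|\bA\cdot\nabla\varphi_\kappa|\le\lambda\lambda_1\big(M^*(t,x,|\bA|/\lambda_1)+m(1)+\varrho_\kappa*\varrho_\kappa*F\big).
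$$
The right-hand side converges in $L^1(Q_T)$. By Vitali's theorem we may pass to the limit in \eqref{eq:mollified}, and \eqref{eq:truncated} follows.

\emph{Case (b).} For small $\varepsilon>0$ let $S_\varepsilon:=\{x\in D:\dist(x,\partial D)\le\varepsilon\}$ and
$$
\psi_\varepsilon(x):=\min\big(1,(\varepsilon^{-1}\dist(x,\R^d\setminus D)-1)_+\big).
$$
By case (a), identity \eqref{eq:truncated} holds with $\psi\psi_\varepsilon$ in place of $\psi$. As $\varepsilon\to0$, every term that does not contain $\nabla\psi_\varepsilon$ converges by dominated convergence. Since $\ell\ge0$, we have $T_k(f)\le\min(|u|,k)$. It remains to prove that
\begin{equation}\label{eq:strip}
\int_0^T\int_{S_{2\varepsilon}}|\bA|\,\frac{\min(|u|,k)}{\varepsilon}\diff x\diff t\to0.
\end{equation}

Let $x\in S_{2\varepsilon}$. By Assumption \ref{ass:D}, $u(t)$ vanishes on at least the fraction $2^{-d}\theta$ of $B_{4\varepsilon}(x)$. Let $\pi_x$ be the probability measure on this ball whose density is proportional to $|x-y|^{1-d}$. Lemma \ref{lem:potential} gives
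$$
\frac{|u(t,x)|}{\varepsilon}\le C(d,\theta)\int_D|\nabla u(t,y)|\diff\pi_x(y)\qquad\text{for a.e. }(t,x)\in(0,T)\times S_{2\varepsilon}.
$$
Choose $\lambda_0$ such that $F:=M(t,x,|\nabla u|/\lambda_0)\in L^1(Q_T)$, and put $\lambda:=\max(4k,2\Lambda\lambda_0C(d,\theta))$. By Lemma \ref{lem:jensen}, applied with radius $4\varepsilon$,
$$
M\Big(t,x,\frac{\min(|u|,k)}{\lambda\varepsilon}\Big)\le m(1)+\int_DF(t,y)\diff\pi_x(y).
$$
The density of $\pi_x$ is symmetric in $x$ and $y$. By \eqref{eq:young} and Fubini's theorem, the integral in \eqref{eq:strip} is at most
$$
\lambda\lambda_1\int_0^T\int_{S_{6\varepsilon}}\big(M^*(t,x,|\bA|/\lambda_1)+m(1)+F\big)\diff x\diff t.
$$
This tends to zero, because $|S_{6\varepsilon}|\to0$.
\end{proof}

\section{Auxiliary lemmas}\label{app:aux}

\begin{lem}[{\cite[Chapter I, Proposition 3.1]{DB}}]\label{lem:embedding}
Let $I$ be an interval, and let $z\in L^\infty(I;L^2(\R^d))$ vanish outside a fixed ball and satisfy $\nabla z\in L^p(I\times\R^d)$. Then
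$$
\int_I\int_{\R^d}|z|^{p(d+2)/d}\diff x\diff t\le C(d,p)\,\|z\|_{L^\infty(I;L^2)}^{2p/d}\int_I\int_{\R^d}|\nabla z|^p\diff x\diff t.
$$
\end{lem}

\begin{lem}[{\cite[Chapter I, Lemma 4.1]{DB}}]\label{lem:iteration}
Let $X_j\ge0$ satisfy $X_{j+1}\le Cb^jX_j^{1+\chi}$, where $C,\chi>0$ and $b>1$. If $X_0\le C^{-1/\chi}b^{-1/\chi^2}$, then $X_j\to0$.
\end{lem}

\begin{lem}[{\cite[Lemma 7.16]{GT}}]\label{lem:potential}
Let $f\in W^{1,1}(\R^d)$, and let $x$ be a Lebesgue point of $f$. If $f$ vanishes on a set $E\subset B_R(x)$ of positive measure, then
$$
|f(x)|\le\frac{C(d)R^d}{|E|}\int_{B_R(x)}\frac{|\nabla f(y)|}{|x-y|^{d-1}}\diff y.
$$
\end{lem}

\end{document}
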